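\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\cD}{\mathcal D}
\newcommand{\sm}{\setminus}

\title{Counting Hamiltonian Cycles below the Dirac Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every Hamiltonian graph on $n$ vertices with minimum degree $d\le n/2$ has at least $(1-o(1))^d(d!)^2$ Hamiltonian cycles, provided that $d\ge \log n\,(\log\log n)^{O(1)}$. This is best possible up to the subexponential factor. The case $d=n/2$ is the conjecture of S\'ark\"ozy, Selkow and Szemer\'edi that was proved by Cuckler and Kahn. Together with their theorem for larger degrees, our result determines the minimum number of Hamiltonian cycles in a Hamiltonian graph, up to a subexponential factor, for every minimum degree from nearly logarithmic upwards.
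\end{abstract}

\section{Introduction}

By Dirac's theorem \cite{Dirac}, minimum degree $n/2$ guarantees a Hamiltonian cycle in a graph on $n\ge3$ vertices. Bondy \cite{Bondy} asked how many cycles it guarantees. Let $h(n,d)$ be the smallest number of Hamiltonian cycles in a \emph{Hamiltonian} $n$-vertex graph with minimum degree at least $d$. S\'ark\"ozy, Selkow and Szemer\'edi \cite{SSS} proved that $h(n,n/2)\ge c^nn!$ for some $c>0$, and conjectured that $c=1/2-o(1)$ works. Cuckler and Kahn \cite{CK} confirmed this by showing that
\begin{equation}\label{eq:CK}
h(n,d)=(1+o(1))^n\, n!\,(d/n)^n\qquad\text{for } n/2\le d<n .
\end{equation}
In this range a random graph is essentially extremal.

The same principle has since been established in hypergraphs of minimum co-degree $\delta n$ with $\delta>1/2$. After work of Ferber, Krivelevich and Sudakov \cite{FKS} and of Glock, Gould, Joos, K\"uhn and Osthus \cite{GGJKO}, Ferber, Hardiman and Mond \cite{FHM} obtained the random count for all non-tight Hamiltonian cycles. Their conjecture for tight cycles was recently proved by Joos and Xie \cite{JX}. See Kwan, Safavi and Wang \cite{KSW} for perfect matchings under other degree conditions.

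In all these results the degree condition does two jobs: it produces one cycle, and it produces many. It is natural to ask what happens below the Dirac threshold, if the first cycle is simply given. For bipartite matchings the answer is a classical theorem of M.~Hall \cite{Hall}: if there is a perfect matching and all degrees on one side are at least $d$, then there are at least $d!$ perfect matchings.

Much less was known for Hamiltonian cycles. Thomassen \cite{Th96} proved that a \emph{bipartite} Hamiltonian graph of minimum degree $d$ has at least $2^{1-d}d!$ Hamiltonian cycles. For general graphs, Bondy and Jackson \cite{BJ} showed that there is a second Hamiltonian cycle once $d$ exceeds a constant times $\log n$. Hor\'ak and Stacho \cite{HS} gave a lower bound that is linear in $d$ when the maximum degree is $O(d)$. In the other direction, Fleischner \cite{Fl} constructed graphs of minimum degree $4$ with exactly one Hamiltonian cycle. We refer to \cite{GJLSZ} for the regular case. We are not aware of an earlier determination of even the order $\log h(n,d)\sim c\,d\log d$, with the correct $c$, for say $d=n/3$.

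To guess the answer, let $d\le n/2$ and join a set $X$ of $d$ vertices completely to the other $n-d$ vertices. On the latter, place $d-1$ isolated vertices and one path through all the rest. This graph is Hamiltonian and has minimum degree at least $d$. Deleting $X$ leaves $d$ paths, and every Hamiltonian cycle alternates between these paths and the vertices of $X$. Hence
\begin{equation}\label{eq:upper}
h(n,d)\le d!\,(d-1)!\qquad\text{for }2\le d\le n/2 .
\end{equation}
We prove that this construction is essentially optimal.

\begin{theorem}\label{thm:main}
There are absolute constants $K$ and $d_0$ such that the following holds. Suppose that $d\ge d_0$, $n\ge 2d$, $\lambda\ge\log d$ and $d\ge\lambda^{K}\log n$. Then every Hamiltonian graph on $n$ vertices with minimum degree at least $d$ has at least
\[
e^{-d/\lambda}\,(d!)^2
\]
Hamiltonian cycles.
\end{theorem}

Taking $\lambda=\log d$ and using \eqref{eq:upper}, we obtain the counterpart of \eqref{eq:CK}.

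\begin{corollary}\label{cor:main}
If $n\to\infty$ and $\log n\,(\log\log n)^{K+1}\le d\le n/2$, then
\[
h(n,d)=(1+o(1))^d\,(d!)^2 .
\]
\end{corollary}

The two formulas agree at $d=n/2$. Our proof does not use \eqref{eq:CK}, so it also gives a new proof of the conjecture from \cite{SSS}. The condition on $d$ is within a power of $\log\log n$ of the Bondy--Jackson condition for a second cycle. If $d\ge(\log n)^{1+\varepsilon}$, then Theorem~\ref{thm:main} determines $h(n,d)$ up to a factor $\exp(d^{1-c})$, where $c=c(\varepsilon)>0$.

\section{Proof outline}

As in \cite{FHM}, we count cycles by counting perfect matchings one layer at a time. Split a Hamiltonian cycle $C$ into two matchings of alternate edges. We aim to replace each of them in about $d!$ ways while keeping a Hamiltonian cycle. The proof has three steps.

$(i)$ We show that a matching can be replaced in about $d!$ ways if it contains a \emph{block}. Roughly, this is a set of not many more than $d$ of its edges whose endpoints keep almost $d$ neighbours among themselves. The main tool is a switching along a cyclic sequence of copies of $K_{2,2}$ (Lemma~\ref{lem:pairs}). It implies that some vertex can use almost all its edges, which allows an induction like that of M.~Hall. For blocks that are not bipartite, we replace the induction by a random greedy process.

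$(ii)$ If $G$ has at most $d^{2d}$ Hamiltonian cycles, we find a cycle $C$ and a subgraph $G'\supseteq C$ such that all but $O(d\log d)$ edges of $C$ lie in every Hamiltonian cycle of $G'$. The graph $G'$ is essentially a random half of $G$, so it still reflects the degrees of $G$.

$(iii)$ We deduce that there is a small \emph{closed} set $D$: every vertex next to $D$ on $C$ has almost all its neighbours in $D$. The set $X$ in the construction above is an example. Closed sets yield blocks for both matchings.

Step $(iii)$ is the heart of the proof. It uses Thomassen's version \cite{Th97} of Thomason's lollipop argument \cite{Tho}. That argument can only reroute a cycle through vertices at which \emph{both} cycle edges may move, whereas we must also use vertices at which only one may. We temporarily join two such vertices by a virtual edge, so that together they act as one vertex with two movable edges. The switching from step $(i)$ removes the virtual edges afterwards.

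Related switchings have been used to split a Hamiltonian cycle into a prescribed number of cycles. Buci\'c, Jahn, Pokrovskiy and Sudakov \cite{BJPS} used blow-ups of alternating cycles, and Espuny D\'iaz, Gir\~ao, Granet and Kronenberg \cite{EGGK} combined $4$-cycle switchings with Thomassen's lemma.

\section{Auxiliary results}

From now on $G=(V,E(G))$, $n$, $d$ and $\lambda$ are as in Theorem~\ref{thm:main}, with $K=4000$ and $d$ sufficiently large. Logarithms are natural, and we omit floors and ceilings. Put
\[
N=d\lambda^{2},\quad s_0=\frac d{\lambda^{3}},\quad s=\frac d{\lambda^{7}},\quad s_1=\frac d{\lambda^{10}},\quad \Delta=\frac d{\lambda^{24}},\quad \tau=\frac d{\lambda^{77}},\quad \rho=\frac1{\lambda^{80}} .
\]
Note that $\tau\ge\lambda^{3900}\log n$.

We write $d_H(v,S)$ for the number of neighbours of $v$ in $S$ in a graph $H$. For a cycle $C$, let $N_C(S)$ be the set of vertices with a $C$-neighbour in $S$. This set may meet $S$. A \emph{dart} of $C$ is an ordered pair $(y,x)$ with $yx\in E(C)$. Its \emph{tail} is $y$ and its \emph{head} is $x$.

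\subsection{Concentration inequalities}

We use two standard estimates, due to Hoeffding and Azuma (see \cite{JLR}).

\begin{lemma}\label{lem:conc}
\begin{enumerate}
\item $\Pr[\mathrm{Bin}(j,1/2)<j/3]\le e^{-j/18}$.
\item If $Z_0,\dots,Z_m$ is a submartingale with $|Z_{t+1}-Z_t|\le c$ for all $t$, then $\Pr[Z_m\le Z_0-x]\le\exp(-x^2/(2mc^2))$ for all $x>0$.
\end{enumerate}
\end{lemma}

\subsection{Funnels and switchings}

\begin{definition}
Let $\cD$ be a finite digraph, with loops allowed, in which some arcs are red. A \emph{funnel} is a nonempty linearly ordered set $Q$ of nodes, together with a set $O(a)\subseteq Q$ of at least $\tau$ out-neighbours for each $a\in Q$. For each $a\in Q$ we require that either all arcs from $a$ to $O(a)$ are red, in which case $a$ is a \emph{base}, or all elements of $O(a)$ precede $a$.
\end{definition}

The next lemma is a robust form of the usual attractor decomposition for B\"uchi games.

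\begin{lemma}\label{lem:rank}
If $\cD$ has no funnel, then there is an integer function $f$ on its nodes such that every node $a$ sends fewer than $\tau$ arcs to nodes $b$ with $f(b)>f(a)$, and fewer than $\tau$ red arcs to nodes $b$ with $f(b)=f(a)$.
\end{lemma}

\begin{proof}
We use induction on the number of nodes. Start with the set $Q$ of nodes that send at least $\tau$ red arcs, and repeatedly append a node that has at least $\tau$ out-neighbours in $Q$. If $Q$ exhausts a nonempty digraph, then it is a funnel. So some nodes remain outside $Q$. Apply induction to $\cD[Q]$, and give all nodes outside $Q$ one common value, smaller than the values on $Q$.
\end{proof}

The following is Thomassen's lemma \cite{Th97}. We include the proof because we need it with parallel edges.

\begin{lemma}\label{lem:lollipop}
Let $S$ be a nonempty independent set in a cycle $C$. For every dart $a$ with head in $S$, let a vertex $\varphi(a)\in S$ be given. Then there is a nonempty set of such darts for which replacing each $a=(y,x)$ in the set by the edge $y\varphi(a)$ gives a cycle through all the vertices of $C$.
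\end{lemma}

\begin{proof}
Split each one-vertex component of $C-S$ into two adjacent vertices, one for each of its darts, and add all the edges $y\varphi(a)$ to $C$. In the resulting multigraph, each end of each of the $|S|$ paths of $C-S$ has exactly two edges to $S$.

Fix $x_0y_0\in E(C)$ with $x_0\in S$. Consider the pairs $(P,e)$ in which $P$ is a Hamiltonian path that starts with the edge $x_0y_0$ and contains $C-S$, and $e=yx$ joins the last vertex $y$ of $P$ to some $x\in S$. Such a path alternates between vertices of $S$ and paths of $C-S$, so it lies in exactly two pairs. If $x\ne x_0$, add $e$ to $P$ and remove the edge $e'$ that follows $x$ on $P$, obtaining $P'$. The map $(P,e)\mapsto(P',e')$ is an involution without fixed points. Hence the number of pairs with $x=x_0$ is even. These pairs are the Hamiltonian cycles containing $x_0y_0$ and $C-S$, so $C$ is not the only one.
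\end{proof}

Let $C$ be a Hamiltonian cycle of the complete graph on $V$. A \emph{pair} consists of two darts $(y,x)$ and $(y',x')$ that lie on disjoint edges and point the same way around $C$. To \emph{reverse} the pair is to replace its two edges by the \emph{tail edge} $yy'$ and the \emph{head edge} $xx'$. This reverses a segment of $C$, so it gives another Hamiltonian cycle. The new edges need not belong to $G$, and we call them \emph{virtual}.

Conversely, if a Hamiltonian cycle contains disjoint edges $yy'$ and $xx'$, then replacing them by a suitable perfect matching between $\{y,y'\}$ and $\{x,x'\}$ gives a Hamiltonian cycle. We call this a \emph{repair}.

\begin{lemma}\label{lem:pairs}
Let $C$ be a Hamiltonian cycle of the complete graph on $V$. Let $Q$ be a nonempty set of at most $4N$ darts of $C$, coloured with two colours, and let $\Omega$ be a nonempty finite set. Suppose that each $a\in Q$ has sets $O(a)\subseteq Q$ and $\Omega(a)\subseteq\Omega$ with $|O(a)|\ge\tau/2$ and $|\Omega(a)|\ge\rho|\Omega|$. Then there are pairs $P_1,\dots,P_r\subseteq Q$, with $1\le r\le\rho^{-13}$, such that:
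\begin{enumerate}
\item the $2r$ darts lie on pairwise disjoint edges, and reversing all the pairs gives a Hamiltonian cycle;
\item if $P_i=\{a,b\}$, then $P_{i+1}\subseteq O(a)\cap O(b)$, with indices modulo $r$;
\item if $P_i=\{a,b\}$, then $a$ and $b$ have the same colour and $|\Omega(a)\cap\Omega(b)|\ge\rho^4|\Omega|/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $q=|Q|$ and $k=\rho^{-13}$. Then $\tau/2\le q\le4N$, and $|O(a)|\ge\rho q$ for all $a$. List $Q$ in order along $C$, and cut the list into $k$ consecutive groups with sizes between $q/(2k)$ and $2q/k$. Divide $Q$ into at most $4k$ classes according to group, direction and colour.

The set $X_a=O(a)\times\Omega(a)$ has density at least $\rho^2$ in $Q\times\Omega$. Call $(a,b)\in Q^2$ \emph{good} if $a$ and $b$ are in the same class and $X_a\cap X_b$ has density at least $\rho^4/2$. A good $(a,b)$ satisfies the conclusion of (iii), and $|O(a)\cap O(b)|\ge\rho^4q/2$.

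Let $S\subseteq Q$ have size at least $\rho^4q/2$, and let $S'$ be its intersection with one class. By Cauchy--Schwarz, the average density of $X_a\cap X_b$ over $a,b\in S'$ is at least $\rho^4$. So at least $\rho^4|S'|^2/2$ elements of $S'\times S'$ are good. Summing over the classes, $S\times S$ has at least $\rho^4|S|^2/(8k)\ge\rho^{12}q^2/(32k)$ good elements.

Choose $a_i$ and $b_i$ uniformly from the $i$th group, with all $2k$ choices independent. The expected number of indices $i$ for which $(a_i,b_i)$ is good and lies in $S\times S$ is at least $\rho^{12}k/128=1/(128\rho)$. Hence there is no such index with probability at most $\exp(-1/(128\rho))\le1/(8q^2)$. We apply this to $S=Q$ and to the sets $O(a)\cap O(b)$ with $(a,b)$ good, which are at most $2q^2$ sets in all. Also, a dart shares a vertex with at most six darts, so the probability that two of the $2k$ choices share a vertex is at most $24k^3/q\le1/4$.

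Fix an outcome in which none of these failures occurs. Some chosen $(a_i,b_i)$ is good, and for each such $i$ there is a good chosen $(a_j,b_j)$ inside $O(a_i)\cap O(b_i)$. Following $i\mapsto j$ until an index repeats gives a cyclic sequence of distinct pairs satisfying (ii) and (iii). These pairs lie in different groups, so they span disjoint segments of $C$, which can be reversed simultaneously.
\end{proof}

We shall apply Lemma~\ref{lem:pairs} to subsets of funnels. In that case, the earliest dart in $P_1\cup\dots\cup P_r$ is a base, by (ii).

\subsection{Counting completions of a matching}

Let $C$ be a Hamiltonian cycle of $G$ and let $M\subseteq E(C)$ be a matching. Write $M(u)$ for the partner of $u$. A \emph{completion} of $M$ is a perfect matching $M'$ of $G[V(M)]$ such that replacing $M$ by $M'$ in $C$ gives a Hamiltonian cycle. In particular $M$ is a completion of itself.

\begin{definition}
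A \emph{one-sided block of order $\ell$} for $M$ is a nonempty set $T\subseteq V(M)$ such that $|T|\le2N$, $T\cap M(T)=\emptyset$, and $d_G(u,M(T))\ge\ell$ for all $u\in T$.

A \emph{two-sided block of order $\ell$} for $M$ is a set $W\subseteq V(M)$ such that $2\ell\le|W|\le2N$, $M(W)=W$, and $G[W]$ has minimum degree at least $\ell$.
\end{definition}

Being a block depends only on $M$ and $G$, and not on the rest of $C$.

\begin{lemma}\label{lem:usable}
Suppose that $|V(M)|\le4N$ and $M\subseteq H\subseteq G[V(M)]$. Call an edge of $H$ \emph{usable} if it lies in a completion of $M$ contained in $H$. Let $\cD$ be the digraph on $V(M)$ with arcs $u\to M(v)$ and $v\to M(u)$ for each $uv\in E(H)$, these arcs being red when $uv$ is not usable. Then $\cD$ has no funnel.
\end{lemma}

\begin{proof}
Identify $u$ with the dart $(u,M(u))$. An arc $a\to b$ then means that the tail of $a$ and the head of $b$ are adjacent in $H$. Given a funnel, apply Lemma~\ref{lem:pairs} with one colour and $|\Omega|=1$. Reverse all the pairs. Then, for each $i$ in turn, repair the tail edge of $P_i$ together with the head edge of $P_{i+1}$. By (ii), the repairs use edges of $H$, so we obtain a completion contained in $H$. One of the darts is a base, and the new edge at its tail corresponds to a red arc. This is a contradiction.
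\end{proof}

\begin{lemma}\label{lem:one}
If $M$ has a one-sided block of order $\ell\ge\tau$, then $M$ has at least $(\ell-\tau)!$ completions.
\end{lemma}

\begin{proof}
We use induction on $\ell$, the case $\ell=\tau$ being trivial. Let $T$ be the block. We may assume that $V(M)=T\cup M(T)$. Let $H$ consist of the edges of $G$ between $T$ and $M(T)$. If every vertex of $T$ lay in at least $\tau$ unusable edges, then $T$ would be a funnel consisting of bases, contrary to Lemma~\ref{lem:usable}. So some $u\in T$ lies in at least $\ell-\tau$ usable edges $ux$.

For each of these, take a completion $M'\subseteq H$ that contains $ux$. In the corresponding Hamiltonian cycle, $T\sm\{u\}$ is a one-sided block of order $\ell-1$ for $M'-ux$. By induction, at least $(\ell-1-\tau)!$ completions of $M$ contain $ux$.
\end{proof}

For two-sided blocks we first show that almost all edges are usable, unless a one-sided block appears.

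\begin{lemma}\label{lem:full}
Let $A=V(M)$ and $H=G[A]$. Suppose that $|A|\le2N$ and that $H$ has minimum degree at least $j+5s$, where $j\ge1$. Then either $M$ has a one-sided block of order $j+3s$, or all but at most $2s$ vertices of $A$ lie in at least $j$ usable edges.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:rank} to the digraph of Lemma~\ref{lem:usable}. Call an edge \emph{bad} if one of its two arcs increases $f$, or is red and preserves $f$. There are at most $4N\tau$ bad edges. So the set $F$ of vertices in at least $s$ bad edges has size at most $8N\tau/s\le s$. Every edge $uv$ that is not bad satisfies
\begin{equation}\label{eq:mono}
f(M(v))\le f(u)\qquad\text{and}\qquad f(M(u))\le f(v).
\end{equation}

Let $T=\{u\in A: f(u)<f(M(u))\}$, so that $T\cap M(T)=\emptyset$. If $u\in T$ and $uv$ is not bad, then \eqref{eq:mono} gives $f(M(v))<f(v)$, that is, $v\in M(T)$. Hence $T\sm F$ is a one-sided block of order $j+3s$, unless it is empty.

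Suppose that $T\subseteq F$. Then $f(u)=f(M(u))$ for all $u\notin F\cup M(F)$. If an edge between two such vertices is not bad, then equality holds in \eqref{eq:mono}, so the edge is usable. Thus each vertex outside $F\cup M(F)$ lies in at least $j+2s$ usable edges.
\end{proof}

\begin{lemma}\label{lem:two}
If $M$ has a two-sided block of order $\ell$, where $d/2\le\ell\le d$, then $M$ has at least $(\ell-s_0)!/(2\,s_0!)$ completions.
\end{lemma}

\begin{proof}
Let $W$ be the block. We may assume that $V(M)=W$. For each $v\in W$, fix a set $S_v$ of exactly $\ell$ neighbours of $v$ in $W$.

We choose a random completion one edge at a time. At time $t$ we have chosen $t$ edges that lie in some completion. Fix such a completion, let $M_t$ consist of its other edges, and put $A_t=V(M_t)$ and $\ell_t=\ell-s_0-t$. We apply the first of the following rules that is relevant.
\begin{enumerate}[label=(\arabic*)]
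\item If $|S_v\cap A_t|<\ell_t+5s$ for some $v\in W$, stop and fail.
\item If $\ell_t=s_0$, stop and output the chosen edges together with $M_t$.
\item If $M_t$ has a one-sided block of order $\ell_t+3s$, stop and output the chosen edges together with a uniformly random completion of $M_t$. There are at least $\ell_t!$ options, by Lemma~\ref{lem:one}.
\item Otherwise, choose one more edge as follows.
\end{enumerate}

By Lemma~\ref{lem:full}, there is a set $A'\subseteq A_t$ of size at least $|A_t|-2s\ge2\ell_t$ whose vertices each lie in at least $\ell_t$ usable edges for $M_t$. For $u\in A'$, let $p(u,\cdot)$ be the uniform distribution on the other ends of $\ell_t$ of these edges. For a probability distribution $\nu$ on $A'$, put $(\nu p)(x)=\sum_u\nu(u)p(u,x)$. The function $1/\ell_t-\nu p$ is nonnegative, and its sum over $A'$ is at least $|A'|/\ell_t-1\ge1$. Restricting it to $A'$ and normalising defines a continuous map from the distributions on $A'$ to themselves. By Brouwer's theorem this map has a fixed point $\nu$. Extending $\nu$ by zero, we have
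\begin{equation}\label{eq:fair}
\nu(x)+(\nu p)(x)\le1/\ell_t\qquad\text{for all }x\in A_t .
\end{equation}
Choose $u$ according to $\nu$, then $x$ according to $p(u,\cdot)$, and add the edge $ux$.

We claim that the process fails with probability at most $1/2$. Fix $v$, and let $Z_t=|S_v\cap A_t|/\ell_t$, kept constant once the process stops. By \eqref{eq:fair}, each vertex is covered at step $t$ with probability at most $1/\ell_t$. Since $\ell_{t+1}=\ell_t-1$, it follows that $(Z_t)$ is a submartingale. We have $Z_{t+1}-Z_t=(Z_t-i)/\ell_{t+1}$ for some $i\in\{0,1,2\}$, so the increments are at most $d/s_0^2=\lambda^6/d$ in absolute value. Now $Z_0\ge1+\lambda^{-3}$, whereas failure at $v$ means that $Z_t<1+5\lambda^{-4}$. By Lemma~\ref{lem:conc}(ii), with $m\le d$ and $x=\lambda^{-3}/2$, this has probability at most $\exp(-d/(8\lambda^{18}))$. A union bound over the at most $2N$ vertices $v$ proves the claim.

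Finally, fix a completion $M^*$. Under rule (4), the new edge belongs to $M^*$ with probability at most $1/\ell_t$. By backward induction on $t$, the probability of outputting $M^*$ from any state at time $t$ is at most $s_0!/\ell_t!$. The lemma follows on taking $t=0$.
\end{proof}

\subsection{Making almost all edges of a cycle forced}

Suppose that $C\subseteq G'\subseteq G$, where $C$ is a Hamiltonian cycle. A \emph{chord} is an edge of $G'$ that is not in $C$. An edge of $C$, and each of its two darts, is \emph{forced} if the edge lies in every Hamiltonian cycle of $G'$, and \emph{free} otherwise.

For a set $B$ of free darts, let $\cD_B$ be the following digraph on all the free darts. There is an arc $a\to b$ if a chord joins the tail of $a$ to the head of $b$, and this arc is red if $a\in B$.

\begin{lemma}\label{lem:local}
If $G$ has at most $d^{2d}$ Hamiltonian cycles, then $C$ and $G'$ can be chosen so that:
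\begin{enumerate}[label=(\alph*)]
\item there are at most $N$ free darts;
\item for every $U\subseteq V$ with $|U|\le3N$, all but at most $3\Delta$ vertices $y$ are joined to $V\sm U$ by at least $d_G(y,V\sm U)/3-3\Delta$ chords;
\item for every set $B$ of at least $\Delta/4$ free darts, $\cD_B$ has a funnel.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a Hamiltonian cycle $C_0$, and let $R$ contain each edge of $G$ independently with probability $1/2$. The expected number of Hamiltonian cycles in $C_0\cup R$ with more than $3d\log d$ edges outside $C_0$ is at most $d^{2d}2^{-3d\log d}=o(1)$.

Next, fix a set $U$ with $|U|\le3N$ and a set $J$ of $\Delta$ vertices. Suppose that every $y\in J$ satisfies
\begin{equation}\label{eq:poor}
d_R(y,V\sm U)<d_G(y,V\sm U)/3-\Delta .
\end{equation}
Put $j_y=d_G(y,V\sm(U\cup J))$. Then $d_R(y,V\sm(U\cup J))<(j_y-2\Delta)/3$, and in particular $j_y>2\Delta$. These last events concern disjoint sets of edges for different $y\in J$. By Lemma~\ref{lem:conc}(i), they all hold with probability at most $e^{-\Delta^2/9}$. There are at most $e^{5N\log n}$ choices of $(U,J)$, and $N\log n=o(\Delta^2)$. We may therefore fix $R$ so that every Hamiltonian cycle in $C_0\cup R$ has at most $3d\log d$ edges outside $C_0$, and so that for every such $U$ fewer than $\Delta$ vertices satisfy \eqref{eq:poor}.

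Choose a Hamiltonian cycle $C\subseteq C_0\cup R$ with as few edges in $C_0$ as possible, and start with $G'=C\cup(R\sm C_0)$. By the choice of $C$, all edges of $C\cap C_0$ are forced. So there are at most $6d\log d\le N$ free darts.

Now, as long as deleting some set of at most $2N\tau$ chords reduces the number of free darts by at least $\Delta/4$, delete such a set. Forced darts stay forced, so (a) holds at the end. At most $8N^2\tau/\Delta\le\Delta^2$ chords are deleted in total, so at most $2\Delta$ vertices lose $\Delta$ or more chords. This gives (b).

Suppose that (c) fails for $B$, and apply Lemma~\ref{lem:rank} to $\cD_B$. Delete every chord that gives an arc increasing $f$ or a red arc preserving $f$. This removes at most $2N\tau$ chords. Suppose that a Hamiltonian cycle $C'$ of the remaining graph omits the edge of some $(y_1,x_1)\in B$. The symmetric difference of $C$ and $C'$ decomposes into alternating closed trails. Write the one through this edge as $x_1y_1x_2y_2\dots x_my_mx_1$, with $x_iy_i\in E(C)\sm E(C')$. The darts $(y_i,x_i)$ are free and form a closed walk in $\cD_B$ that uses only surviving chords. Hence $f$ never increases along this walk, and it strictly decreases at the first step. This is impossible. So the deletion makes all of $B$ forced, contradicting the fact that the deletion process had stopped.
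\end{proof}

\subsection{Finding a block}

In this subsection, $C$ and $G'$ are given by Lemma~\ref{lem:local}. The following is the key lemma.

\begin{lemma}\label{lem:key}
Let $A\subseteq V$ be nonempty, and suppose that every vertex of $N_C(A)$ is joined to $A$ by at least $\Delta$ chords. Then there is a nonempty set $D\subseteq A$, with $|D|\le N$, such that every vertex of $N_C(D)$ is joined to $A\sm D$ by fewer than $\Delta$ chords.
\end{lemma}

\begin{proof}
We build a sequence $Q$ of darts with heads in $A$. It begins with all the forced darts that have their head in $A$. We then repeatedly append a new free dart, with head in $A$, whose tail is joined by at least $\Delta$ chords to heads of darts already in $Q$. When this is no longer possible, let $D$ be the set of vertices of $A$ that are not the head of any dart in $Q$.

Both darts into a vertex of $D$ are free, and neither can be appended. Hence $|D|\le N$, and $D$ has the required property. It remains to prove that $D\ne\emptyset$. We suppose that $D=\emptyset$, and construct a Hamiltonian cycle of $G'$ that omits a forced edge.

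For $x\in A$, call the earliest dart of $Q$ with head $x$ the \emph{main} dart of $x$. Call the other dart of $C$ with head $x$ its \emph{spare} dart. We say that $x$ is \emph{rigid} if both are forced. If $x$ is not rigid, then its spare dart is free, so at most $N$ vertices of $A$ are not rigid.

For every $a\in Q$, choose a set $L(a)\subseteq A$ of $\Delta$ vertices joined to the tail of $a$ by chords. When $a$ is free, we do this so that the main darts of the vertices in $L(a)$ all precede $a$. We shall select disjoint sets of one or two vertices, called \emph{ports}, so that every $L(a)$ contains a port.

\medskip\noindent\emph{Step 1: ports with two vertices.}
We proceed in rounds, maintaining a Hamiltonian cycle $C^*$ of the complete graph on $V$. Initially $C^*=C$, and each round reverses some pairs of free darts. Let $Z$ consist of the ends of the edges removed so far, together with their $C$-neighbours. We shall check below that always $|Z|\le\tau/8$.

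At the start of a round, let $\Omega$ be the set of $a\in Q$ such that $L(a)$ has at least $\Delta/2$ non-rigid vertices and contains no port yet. We stop if $\Omega$ is empty. Otherwise, call a non-rigid vertex \emph{popular} if it lies in $L(a)$ for at least $\rho|\Omega|$ darts $a\in\Omega$. By double counting, there are at least $\Delta/2-\rho N\ge\Delta/4$ popular vertices. Let $B$ be the set of their spare darts.

By Lemma~\ref{lem:local}(c), $\cD_B$ has a funnel, and its bases lie in $B$. Remove from the funnel, and from all its sets $O(b)$, the at most $4|Z|\le\tau/2$ darts with an end in $Z$. The remaining darts are darts of $C^*$. Colour them according to whether they belong to $B$. For $b\in B$ with head $x$, put $\Omega(b)=\{a\in\Omega:x\in L(a)\}$. For $b\notin B$, put $\Omega(b)=\Omega$.

Apply Lemma~\ref{lem:pairs} to $C^*$ and reverse the resulting pairs $P_1,\dots,P_r$. One of their darts is a base, so by (iii) one pair is contained in $B$. It consists of the spare darts of two vertices $x$ and $x'$. We declare $\{x,x'\}$ to be a port, and note that $xx'$ is now a virtual edge of $C^*$. By (iii), this port lies in $L(a)$ for at least $\rho^4|\Omega|/2$ darts $a\in\Omega$.

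Initially $|\Omega|\le2n$, so there are at most $\rho^{-5}\log n$ rounds. Each adds at most $8\rho^{-13}$ vertices to $Z$. Hence $|Z|\le8\rho^{-18}\log n\le\tau/8$ throughout, as required.

The edges removed in all the rounds are pairwise disjoint. Consequently, the two edges of the final cycle $C^*$ that leave a port $\{x,x'\}$ are those of the main darts of $x$ and $x'$. By the definition of $Z$, no edge of $C^*$ joins two different ports.

\medskip\noindent\emph{Step 2: ports with one vertex.}
Suppose that $L(a)$ does not yet contain a port. Then it has at least $\Delta/4$ rigid vertices outside $Z$. Among them are $\Delta/20$ vertices at pairwise distance at least $3$ on $C$. Select every rigid vertex outside $Z$ independently with probability $1/2$, and declare $\{x\}$ to be a port if $x$ is selected and its two $C$-neighbours are not. Then $L(a)$ fails to contain a port with probability at most $(7/8)^{\Delta/20}<1/(2n)$. So we can fix an outcome in which every $L(a)$ contains a port. It is still true that no edge of $C^*$ joins two different ports.

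\medskip\noindent\emph{Step 3: rerouting the cycle.}
Contract the virtual edge inside each two-vertex port. The ports now form a nonempty independent set in the contracted cycle. The darts into a port are either two forced darts or the main darts of its two vertices, so they all belong to $Q$. For each such dart $a$, let $\varphi(a)$ be a port contained in $L(a)$. This is not the port that $a$ enters, since the head of $a$ is not in $L(a)$. Lemma~\ref{lem:lollipop} gives a new cycle, obtained by moving a nonempty set of these darts.

Let $a$ be the earliest moved dart in $Q$. The port $\varphi(a)$ gains an edge, so one of its own two darts, say $b$, is also moved. Either $b$ is forced, or it is the main dart of a vertex of $L(a)$. If $a$ were free, then $b$ would precede $a$ in both cases. Hence $a$ is forced.

Now undo the contractions. The tail of a moved dart is joined by chords to \emph{all} vertices of its new port. So at each two-vertex port we can attach the two outgoing edges to different vertices, leaving any unmoved edge in place. This gives a Hamiltonian cycle on $V$ that consists of edges of $C$, chords, and all the virtual edges.

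Finally, for each round of Step 1 and each $i$, repair the tail edge of $P_i$ together with the head edge of $P_{i+1}$. By Lemma~\ref{lem:pairs}(ii) and the definition of $\cD_B$, the repairs use only chords. The result is a Hamiltonian cycle of $G'$ that omits the edge of $a$. This contradicts the fact that $a$ is forced.
\end{proof}

We next pass from chords back to edges of $G$.

\begin{lemma}\label{lem:closed}
Let $U\subsetneq V$ with $|U|\le N$, and suppose that $d_G(y,V\sm U)\ge d/2$ for all $y\in N_C(V\sm U)$. Then there is a nonempty set $D\subseteq V\sm U$, with $|D|\le N$, such that every vertex of $N_C(D)$ has at most $24\Delta$ neighbours outside $U\cup D$.
\end{lemma}

\begin{proof}
Let $F_0$ be the set of at most $3\Delta$ exceptional vertices for $U$ in Lemma~\ref{lem:local}(b). Put $A=V\sm(U\cup N_C(F_0))$. This set is nonempty, because $|V\sm U|\ge d/2$. No vertex of $N_C(A)$ lies in $F_0$, so each is joined to $A$ by at least $d/6-9\Delta\ge d/7$ chords. Let $D_0$ be given by Lemma~\ref{lem:key}. Then $|D_0|\ge d/7-\Delta$.

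The complement of $A\sm D_0$ has size at most $3N$. Let $F_1$ be its set of exceptional vertices, and put $D=D_0\sm N_C(F_1)$, which is nonempty. Every $y\in N_C(D)$ lies outside $F_1$, so $d_G(y,A\sm D_0)<12\Delta$. Every other neighbour of $y$ outside $U\cup D$ lies in $N_C(F_0\cup F_1)$, a set of size at most $12\Delta$.
\end{proof}

Call a nonempty set $D\subseteq V$ \emph{$\sigma$-closed} if every vertex of $N_C(D)$ has at most $\sigma$ neighbours outside $D$ in $G$. A closed set either contains a closed set that is independent in $C$, or is nearly disconnected from the rest of $G$.

\begin{lemma}\label{lem:dich}
Let $D$ be $\sigma$-closed with $|D|\le2N$. Suppose that $\sigma\le\xi\le d/10$ and $4N\sigma\le\xi^2$. Then one of the following holds:
\begin{enumerate}
\item $D$ has a $4\xi$-closed subset that is independent in $C$;
\item there is a set $F\supseteq N_C(D)\sm D$, with $|F|\le\xi$, such that every vertex outside $D\cup F$ has at most $3\xi$ neighbours in $D$.
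\end{enumerate}
\end{lemma}

\begin{proof}
Put $Y=N_C(D)$, and let $F$ be the set of vertices outside $D$ with more than $\xi$ neighbours in $Y$. Then $|F|\le4N\sigma/\xi\le\xi$. Let $D'=D\sm(Y\cup N_C(F))$.

A vertex of $N_C(D')$ lies outside $D\cup F$. It therefore has at most $\xi$ neighbours in $Y$, at most $2\xi$ in $N_C(F)$, and at most $\sigma$ outside $D$. So (i) holds if $D'\neq\emptyset$.

If $D'=\emptyset$, then $|D\sm Y|\le2\xi$, so every vertex outside $D\cup F$ has at most $3\xi$ neighbours in $D$. Every vertex of $Y$ has at least $d-\sigma>3\xi$ neighbours in $D$, so $Y\subseteq D\cup F$. Thus (ii) holds.
\end{proof}

\begin{corollary}\label{cor:block}
Every matching $M\subseteq E(C)$ that misses at most one vertex has a one-sided or two-sided block of order $d-5s_0$.
\end{corollary}

\begin{proof}
Suppose first that some $4s_0$-closed set $D$ with $|D|\le2N$ is independent in $C$. Then $M(D\cap V(M))$ is a one-sided block of order $d-4s_0-1$, and we are done. So we may assume that outcome (ii) holds whenever we apply Lemma~\ref{lem:dich} with $\xi\le s_0$.

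We claim that there is a $4s_1$-closed set $D$ with $2d-8s_1\le|D|\le2N$. Lemma~\ref{lem:closed} with $U=\emptyset$ gives a $24\Delta$-closed set $D_1$ with $d-s_1\le|D_1|\le N$. If $|D_1|\ge2d-3s_1$, take $D=D_1$.

Otherwise, apply Lemma~\ref{lem:dich} to $D_1$ with $\xi=s_1$, and put $U=D_1\cup F\cup N_C(F)$. Then $|U\sm D_1|\le3s_1$, so $|U|<2d\le n$. Since $N_C(D_1\cup F)\subseteq U$, every vertex of $N_C(V\sm U)$ lies outside $D_1\cup F$, and hence has at most $6s_1$ neighbours in $U$. Lemma~\ref{lem:closed} now gives a set $D_2\subseteq V\sm U$, and necessarily $|D_2|\ge d-7s_1$. The set $D=D_1\cup D_2$ is $4s_1$-closed, which proves the claim.

Apply Lemma~\ref{lem:dich} to $D$ with $\xi=s_0$. It shows that $|N_C(D)\sm D|\le s_0$. Let $W$ be the union of the edges of $M$ contained in $D$. Then $|D\sm W|\le s_0+1$ and $W\subseteq N_C(D)$. Hence $G[W]$ has minimum degree at least $d-4s_1-s_0-1$, and $|W|\ge2d-8s_1-s_0-1$. So $W$ is a two-sided block of order $d-5s_0$.
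\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $(d!)^2\le d^{2d}$, we may assume that $G$ has at most $d^{2d}$ Hamiltonian cycles. Let $C$ be given by Lemma~\ref{lem:local}. If $n$ is odd, set aside one edge $e_0$ of $C$. Split the remaining edges alternately into two matchings $M_1$ and $M_2$, each of which misses at most one vertex.

By Corollary~\ref{cor:block}, both matchings have a block of order $d-5s_0$. By Lemmas~\ref{lem:one} and~\ref{lem:two}, each of them has at least
\[
\Phi=\frac{(d-6s_0)!}{2\,s_0!}\ge\frac12\,d!\,d^{-7s_0}
\]
completions, with respect to any Hamiltonian cycle that contains it.

Replace $M_1$ by a completion $M_1'$. The new cycle still contains $M_2$, so we may then replace $M_2$ by a completion $M_2'$. This gives at least $\Phi^2$ pairs $(M_1',M_2')$. Each pair is a proper two-colouring of the edges of the resulting cycle, apart from $e_0$ when $n$ is odd. So every cycle arises from at most two pairs. The number of Hamiltonian cycles of $G$ is therefore at least
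\[
\frac{\Phi^2}2\ge\frac18\,(d!)^2\exp\left(-\frac{14\,d\log d}{\lambda^3}\right)\ge e^{-d/\lambda}(d!)^2 .\qedhere
\]
\end{proof}

\section{Concluding remarks and open problems}

We have made no attempt to optimise $K$. Our method needs $d$ to exceed $\log n$ by a power of $\log\log n$, because the ports in Lemma~\ref{lem:key} must serve up to $2n$ neighbourhoods at once. It says nothing about smaller degrees.

\begin{question}
Does the formula in Corollary~\ref{cor:main} hold whenever $d\le n/2$ and $d/\log n\to\infty$?
\end{question}

It would also be interesting to know the correct subexponential factor, for example whether $h(n,d)\ge(d!)^2\exp(-(\log n)^{O(1)})$.

Finally, the results of \cite{FHM,JX,KSW} suggest the same problem for hypergraphs, which we have not addressed. The construction behind \eqref{eq:upper} has a natural analogue for perfect matchings. Let $k\mid n$ and $d<n/k$. Take all $k$-sets that meet a fixed set $X$ of $d$ vertices, and add a matching that covers $n-kd$ vertices outside $X$. This $k$-graph has minimum co-degree at least $d$ and exactly $((k-1)d)!/((k-1)!)^d$ perfect matchings.

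\begin{question}
Fix $k\ge3$ and $0<\delta<1/k$, and let $d=\delta n$. Does every $n$-vertex $k$-graph with minimum co-degree at least $d$ and at least one perfect matching have at least
\[
(1-o(1))^d\,\frac{((k-1)d)!}{((k-1)!)^d}
\]
perfect matchings? What is the corresponding bound for Hamiltonian $\ell$-cycles when $\delta$ is small?
\end{question}

\begin{thebibliography}{99}

\bibitem{Bondy} J.A.~Bondy, Basic graph theory: paths and circuits, in \emph{Handbook of Combinatorics}, Vol.~1, Elsevier, 1995, 3--110.

\bibitem{BJ} J.A.~Bondy and B.~Jackson, Vertices of small degree in uniquely Hamiltonian graphs, \emph{J. Combin. Theory Ser. B} 74 (1998), 265--275.

\bibitem{BJPS} M.~Buci\'c, E.~Jahn, A.~Pokrovskiy and B.~Sudakov, 2-factors with $k$ cycles in Hamiltonian graphs, \emph{J. Combin. Theory Ser. B} 144 (2020), 150--166.

\bibitem{CK} B.~Cuckler and J.~Kahn, Hamiltonian cycles in Dirac graphs, \emph{Combinatorica} 29 (2009), 299--326.

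\bibitem{Dirac} G.A.~Dirac, Some theorems on abstract graphs, \emph{Proc. London Math. Soc.} (3) 2 (1952), 69--81.

\bibitem{EGGK} A.~Espuny D\'iaz, A.~Gir\~ao, B.~Granet and G.~Kronenberg, On 2-factors of Hamiltonian graphs, arXiv:2605.11288.

\bibitem{FHM} A.~Ferber, L.~Hardiman and A.~Mond, Counting Hamiltonian cycles in Dirac hypergraphs, arXiv:2110.15475.

\bibitem{FKS} A.~Ferber, M.~Krivelevich and B.~Sudakov, Counting and packing Hamilton $\ell$-cycles in dense hypergraphs, \emph{J. Comb.} 7 (2016), 135--157.

\bibitem{Fl} H.~Fleischner, Uniquely Hamiltonian graphs of minimum degree 4, \emph{J. Graph Theory} 75 (2014), 167--177.

\bibitem{GGJKO} S.~Glock, S.~Gould, F.~Joos, D.~K\"uhn and D.~Osthus, Counting Hamilton cycles in Dirac hypergraphs, \emph{Combin. Probab. Comput.} 30 (2021), 631--653.

\bibitem{GJLSZ} J.~Goedgebeur, J.~Jooken, O.-H.S.~Lo, B.~Seamone and C.T.~Zamfirescu, Few hamiltonian cycles in graphs with one or two vertex degrees, arXiv:2211.08105.

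\bibitem{Hall} M.~Hall, Jr., Distinct representatives of subsets, \emph{Bull. Amer. Math. Soc.} 54 (1948), 922--926.

\bibitem{HS} P.~Hor\'ak and L.~Stacho, A lower bound on the number of hamiltonian cycles, \emph{Discrete Math.} 222 (2000), 275--280.

\bibitem{JLR} S.~Janson, T.~{\L}uczak and A.~Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.

\bibitem{JX} F.~Joos and X.~Xie, Counting tight Hamilton cycles in Dirac hypergraphs, arXiv:2604.14978.

\bibitem{KSW} M.~Kwan, R.~Safavi and Y.~Wang, Counting perfect matchings in Dirac hypergraphs, arXiv:2408.09589.

\bibitem{SSS} G.N.~S\'ark\"ozy, S.M.~Selkow and E.~Szemer\'edi, On the number of Hamiltonian cycles in Dirac graphs, \emph{Discrete Math.} 265 (2003), 237--250.

\bibitem{Tho} A.G.~Thomason, Hamiltonian cycles and uniquely edge colourable graphs, \emph{Ann. Discrete Math.} 3 (1978), 259--268.

\bibitem{Th96} C.~Thomassen, On the number of Hamiltonian cycles in bipartite graphs, \emph{Combin. Probab. Comput.} 5 (1996), 437--442.

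\bibitem{Th97} C.~Thomassen, Chords of longest cycles in cubic graphs, \emph{J. Combin. Theory Ser. B} 71 (1997), 211--214.

\end{thebibliography}
\end{document}
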